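# A non-amenable Wiener group, and unique C\*-norms for elementary amenable groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Wiener's Tauberian theorem can hold for a non-amenable group. In fact, every countable group embeds in a finitely generated Kazhdan group whose ℓ¹-algebra has exactly three closed ideals. We also prove that ℓ¹(G) has a unique C\*-norm for every elementary amenable group G, and we answer a question of Austad and Thiel on the separation of ideals.

## 1. Introduction

Ideals are two-sided. Groups are discrete unless stated otherwise, and δ_g is the point mass at g.

### The Wiener property

A locally compact group G is *Wiener* if every proper closed ideal of L¹(G) is annihilated by an irreducible unitary representation. For G = ℝ this is Wiener's Tauberian theorem. Nilpotent groups [Lu] and compactly generated groups of polynomial growth [Lo] are Wiener. Non-compact connected semisimple Lie groups are not [Le, Appendix].

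Must a Wiener group be amenable? For the related Hermitian property, Samei and Wiersma proved that the answer is yes [SW]. In 2026, Carter and White [CW] showed that many non-amenable totally disconnected groups are not Wiener, and recorded that no non-amenable Wiener group was known. Our main theorem settles the question.

Let L be the Leavitt algebra over 𝔽₂. It has generators s₀, s₁, t₀, t₁ and relations

$$t_0s_0=t_1s_1=1,\qquad t_0s_1=t_1s_0=0,\qquad s_0t_0+s_1t_1=1 .$$

We write EL₄(R) for the group generated by the elementary 4×4 matrices over a ring R.

**Theorem A.** *Let B be a simple unital 𝔽₂-algebra with centre 𝔽₂, for example B = 𝔽₂. Put G_B = EL₄(B⊗L).*

1. *Every non-zero ideal of ℓ¹(G_B) or of ℂ[G_B] contains 1−δ_g for all g ∈ G_B. Thus the only closed ideals of ℓ¹(G_B) are 0, the augmentation ideal {f : ∑f(g) = 0}, and ℓ¹(G_B).*
2. *G_B is Wiener and non-amenable. If B is finitely generated, then G_B is finitely generated and has property (T).*
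3. *Every countable group embeds in G_B for some finitely generated B.*

For B = 𝔽₂, the group G_B is known to be the unit group of L and to be finitely presented [U1, U2]. So there is a finitely presented non-amenable Wiener group. We do not use these two facts in the proofs. Infinitely generated groups with the property in (1) for the algebraic group ring go back to [BHPS].

### Uniqueness of the C\*-norm

A group G is *C\*-unique* if ℓ¹(G) has exactly one C\*-norm. Such a group is amenable, and Leung and Ng asked whether the converse holds [LN]. The converse was known for groups of polynomial growth [BLSV]. The strongest previous result I know is due to Austad and Raum [AR], and covers locally virtually polycyclic groups and metabelian groups.

Austad and Raum also studied the *intersection property*: every non-zero closed ideal of C\*ᵣ(G) contains a non-zero element of ℓ¹(G). They proved it, together with a version for crossed products, for acylindrically hyperbolic groups, lattices in connected Lie groups, and linear groups over the integers of a number field.

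Call G *micro-supported* if it acts faithfully by homeomorphisms on a non-empty Hausdorff space so that every non-empty open set supports a non-trivial element of G.

**Theorem B.** *Suppose that every amenable subgroup of G is elementary amenable, or that G is micro-supported. Then every non-zero closed ideal of C\*ᵣ(G) contains a non-zero element of ℓ¹(H) for some finitely generated virtually abelian subgroup H. In particular:*

- *all elementary amenable groups, hence all solvable groups, are C\*-unique;*
- *all amenable micro-supported groups, such as the Grigorchuk group, are C\*-unique;*
- *all linear groups, over any field, have the intersection property.*

This does not settle the Leung–Ng question for arbitrary amenable groups.

Austad and Thiel asked whether, for every discrete group, the closed ideals of C\*ᵣ(G) are even determined by their intersections with ℓ¹(G) [AT, Question D]. They are not.

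**Theorem C.** *There is a finitely generated group G such that two distinct closed ideals of C\*ᵣ(G) have the same intersection with ℓ¹(G).*

### The method

One step in the proof of Theorem B (Lemma 3) uses the argument of Cabral, Forger and Melo [CFM, Theorem 2.5], which builds on work of Blackadar and Cuntz. To show that an ideal meets a dense subalgebra, they approximate an element of the ideal from the subalgebra. A spectral cut-off then removes the error exactly.

Their argument needs the subalgebra to be closed under smooth functional calculus. For ℓ¹(G) this forces G to be Hermitian, and a finitely generated Hermitian group is virtually nilpotent [Om]. We therefore perform the cut-off inside a virtually abelian subgroup chosen to suit the ideal. Theorem B does this for the inclusion ℓ¹(G) ⊂ C\*ᵣ(G). Theorem A uses a loosely analogous cut-off, by a projection, for the inclusion ℂ[G] ⊂ ℓ¹(G).

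## 2. Proof of Theorem A

### 2.1. Notation

Put R = B⊗L, so that B commutes with the s_i and t_i. The algebra L is non-zero. Indeed, it acts on the vector space with basis the infinite binary sequences: s_i prepends i, and t_i deletes an initial i or gives 0.

For a binary word α = i₁…i_n, put s_α = s_{i₁}⋯s_{i_n} and t_α = t_{i_n}⋯t_{i₁}. Two words are *incomparable* if neither is a prefix of the other. An *antichain* is a set of pairwise incomparable words. We have

$$t_\alpha s_\alpha=1,\qquad t_\alpha s_\beta=0\ \ (\alpha,\beta\text{ incomparable}),\qquad \sum_{|\alpha|=m}s_\alpha t_\alpha=1 .$$

Every element of R is a B-linear combination of monomials s_αt_β.

For incomparable α, β and r ∈ R, put x_{α,β}(r) = 1 + s_α r t_β. This element is its own inverse. Direct multiplication gives

$$x_{\alpha,\beta}(r)=\prod_{i,j\in\{0,1\}}x_{\alpha i,\beta j}(t_irs_j), \tag{1}$$

$$[x_{\alpha,\gamma}(r),x_{\gamma,\beta}(r')]=x_{\alpha,\beta}(rr')\qquad(\alpha,\beta,\gamma\text{ pairwise incomparable}). \tag{2}$$

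Let G be the subgroup of R^× generated by all x_{α,β}(r).

Index 4×4 matrices by words of length 2. The ring isomorphism M₄(R) → R given by (r_{αβ}) ↦ ∑ s_α r_{αβ} t_β maps EL₄(R) into G. We check that the image contains every x_{α,β}(r). By (1) we may assume |α|, |β| ≥ 2. If α and β have different prefixes of length 2, then x_{α,β}(r) is the image of an elementary matrix. Otherwise apply (2), with γ any other word of length 2. So we may identify G with G_B.

Let Σ and Ω be disjoint finite sets of words whose union is an antichain. Put

$$M(\Sigma,\Omega)=\sum_{\sigma\in\Sigma,\ \omega\in\Omega}s_\sigma R\,t_\omega,\qquad M_B(\Sigma,\Omega)=\sum_{\sigma\in\Sigma,\ \omega\in\Omega}s_\sigma B\,t_\omega .$$

These sums are direct, since the (σ,ω) coefficient of y is t_σ y s_ω. The product of any two elements of M(Σ,Ω) is zero. Hence y ↦ 1+y embeds the additive group M(Σ,Ω) in G.

For a finite 𝔽₂-subspace Y ⊂ M(Σ,Ω) and a linear map χ: Y → 𝔽₂, put

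$$p_{Y,\chi}=\frac1{|Y|}\sum_{y\in Y}(-1)^{\chi(y)}\delta_{1+y}\in\mathbb C[G].$$

This is a joint spectral projection of commuting involutions. It is an idempotent of ℓ¹-norm 1. Multiplying it on either side by δ_{1+y}, for y ∈ Y, multiplies it by (−1)^{χ(y)}. These projections are our cut-offs.

### 2.2. A cut-off that removes a given finite set

The next lemma gives a compression of the kind used in simplicity proofs for crossed products. The marker words are modelled on Cuntz's proof that 𝒪_n is simple [Cu].

**Lemma 1.** *Let P ⊂ G∖{1} be finite. There are an antichain Σ ⊔ Ω ⊔ {ξ,ζ} with ξ ≠ ζ and |ξ|, |ζ| ≥ 3, a finite subspace Y ⊂ M_B(Σ,Ω), and a linear map χ: Y → 𝔽₂, such that p = p_{Y,χ} satisfies*

$$p\,\delta_g\,p=0\qquad(g\in P).$$

*Proof.* Use the identity s_αt_β = ∑_{|η|=j} s_{αη}t_{βη}. For large enough m ≥ 1, it gives for each g ∈ P expansions with coefficients in B of the form

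$$g=\sum_{|\beta|=m,\ |\alpha|\le2m}b_{\alpha\beta}\,s_\alpha t_\beta,\qquad g^{-1}=\sum_{|\beta|=m,\ |\alpha|\le2m}b'_{\beta\alpha}\,s_\beta t_\alpha .$$

Call the words 10^k1 with k > 2m *markers*. If |α| ≤ 2m and μ is a marker, then αμ has exactly one maximal run of more than 2m zeros. The position and length of that run determine |α| and μ. So the words αμ are incomparable for distinct pairs (α,μ).

Choose markers ξ, ζ, μ(g,β) and ν(g,β), for g ∈ P and |β| = m, all distinct. Put

$$\Sigma_g=\{\alpha\mu(g,\beta)\},\qquad \Omega_g=\{\alpha\nu(g,\beta)\}\qquad(|\alpha|\le 2m,\ |\beta|=m).$$

Let Σ = ⋃Σ_g and Ω = ⋃Ω_g.

Fix g ∈ P and define

$$u=\sum_{|\beta|=m}s_{\beta\mu(g,\beta)},\qquad v=\sum_{|\beta|=m}t_{\beta\nu(g,\beta)} .$$

Then u has a left inverse, and vs_ω = 1 for some ω ∈ Ω_g. Moreover,

$$gu=\sum b_{\alpha\beta}\,s_{\alpha\mu(g,\beta)},\qquad vg^{-1}=\sum b'_{\beta\alpha}\,t_{\alpha\nu(g,\beta)} . \tag{3}$$

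So for every c ∈ B, both ucv and g(ucv)g⁻¹ lie in M_B(Σ_g,Ω_g).

We claim that these two elements differ for some c ∈ B. Suppose not. Take c = 1 and multiply on the right by s_ω. This gives guz = u, where z = vg⁻¹s_ω lies in B by (3). Since u commutes with B, we get (gz−1)u = 0.

Write gz−1 = ∑ c_{αβ}s_αt_β with c_{αβ} ∈ B, |β| = m and |α| ≤ 2m. Then

$$c_{\alpha\beta}=t_{\alpha\mu(g,\beta)}(gz-1)u=0 .$$

So g⁻¹ = z lies in B, and g commutes with u and v. Our assumption now reads u(gcg⁻¹−c)v = 0 for all c ∈ B. Cancelling u and v shows that z is central in B. Hence z = 1 and g = 1, a contradiction.

Choose c as in the claim, and put y_g = ucv and y′_g = gy_gg⁻¹. These elements are distinct and conjugate, so both are non-zero. They are therefore linearly independent over 𝔽₂. The spaces M_B(Σ_g,Ω_g) form a direct sum, so all 2|P| elements y_g, y′_g are linearly independent.

Let Y be their span, and define χ by χ(y_g) = 0 and χ(y′_g) = 1. Then

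$$p\,\delta_g\,p=p\,\delta_g\,\delta_{1+y_g}\,p=p\,\delta_{1+y'_g}\,\delta_g\,p=-p\,\delta_g\,p .\qquad\blacksquare$$

### 2.3. The ideal generated by a cut-off

**Lemma 2.** *Let p = p_{Y,χ} be as in Lemma 1. If an ideal J of ℂ[G] contains p, then it contains 1−δ_g for every g ∈ G.*

*Proof.* Put q = s_ξt_ζ, and fix N with 2^N > |Y|.

*Step 1. For each non-zero y ∈ Y there are w₁,…,w_N ∈ M({ξ},Σ) and w′₁,…,w′_N ∈ M(Ω,{ζ}) such that*

$$w_iyw'_i=q,\qquad w_iyw'_j=0\quad(i\ne j). \tag{4}$$

Choose σ ∈ Σ and ω ∈ Ω with b = t_σys_ω ≠ 0. Since b ∈ B and B is simple, we can write 1 = ∑_{k=1}^n c_k b d_k with c_k, d_k ∈ B. Take pairwise incomparable words η(i,k), for i ≤ N and k ≤ n. Then (4) holds for

$$w_i=s_\xi\Big(\sum_k c_kt_{\eta(i,k)}\Big)t_\sigma,\qquad w'_j=s_\omega\Big(\sum_k d_ks_{\eta(j,k)}\Big)t_\zeta .$$

Let X and X′ be the finite 𝔽₂-spaces spanned by all the w_i and all the w′_j respectively, as y ranges over Y∖{0}. Let V be the span of Y, XY, YX′, XYX′ and q. It is a finite subspace of M(Σ∪{ξ}, Ω∪{ζ}).

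*Step 2. If ℓ: V → 𝔽₂ is linear and ℓ(q) = 1, then there are w ∈ X and w′ ∈ X′ with*

$$\ell\big((1+w)y(1+w')\big)=\chi(y)\quad\text{for all }y\in Y. \tag{5}$$

Choose w ∈ X and w′ ∈ X′ independently and uniformly at random. Put

$$\theta(y)=\mathbb E\,(-1)^{\ell((1+w)y(1+w'))}.$$

Then θ(0) = 1. Let y ≠ 0. For fixed w, the average over w′ vanishes unless the linear form w′ ↦ ℓ(yw′)+ℓ(wyw′) is zero on X′. By (4), the linear map w ↦ ℓ(wy·) from X to the dual of X′ has rank at least N. So that form is zero for at most a fraction 2^{−N} of the elements w. Hence |θ(y)| ≤ 2^{−N}.

Both sides of (5) are linear in y. By orthogonality of characters, the probability that (5) holds is

$$\frac1{|Y|}\sum_{y\in Y}(-1)^{\chi(y)}\theta(y)\ \ge\ \frac{1-|Y|\,2^{-N}}{|Y|}\ >\ 0 .$$

*Step 3. The ideal J contains 1−δ_{1+q}.*

Let ℓ, w, w′ be as in Step 2. For y ∈ Y, the products w², w′², ww′, w′w, yw and w′y all vanish. So h = (1+w)(1+w′) ∈ G satisfies h² = 1 and

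$$h(1+y)h^{-1}=1+(1+w)y(1+w').$$

By (5), p_{V,ℓ}·δ_h p δ_h = p_{V,ℓ}. Thus p_{V,ℓ} ∈ J. Summing over all ℓ with ℓ(q) = 1 gives (1−δ_{1+q})/2 ∈ J.

*Step 4. Conclusion.*

The set K = {g : 1−δ_g ∈ J} is a normal subgroup of G, and it contains 1+q = x_{ξ,ζ}(1). Let α and β be incomparable words of length at least 3. There are eight words of length 3, so we can choose two of them, γ and γ′, that are not prefixes of ξ, ζ, α or β. By (2), K contains in turn

$$x_{\xi,\gamma'}(1),\qquad x_{\gamma,\gamma'}(1),\qquad x_{\gamma,\beta}(1),\qquad x_{\alpha,\beta}(r)\quad(r\in R).$$

By (1), elements of the last kind generate G. So K = G. ∎

### 2.4. End of the proof

**Part (1).** Let I be a non-zero ideal of ℓ¹(G). Translating and scaling, we find f ∈ I whose coefficient at the identity is 1. Choose a finite set P ⊂ G∖{1} such that

$$f=1+\sum_{g\in P}f(g)\delta_g+f',\qquad\|f'\|_1<1 .$$

Take p from Lemma 1 and put r = pf′p. Then ‖r‖₁ < 1 and

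$$pfp=p+r=p(1+r).$$

Since 1+r is invertible in ℓ¹(G), we get p ∈ I. Lemma 2, applied to I ∩ ℂ[G], shows that 1−δ_g ∈ I for all g. The same proof works for ideals of ℂ[G], with f′ = 0.

The closed span of the elements 1−δ_g is the augmentation ideal, which has codimension one. This gives the list of closed ideals.

**Part (2).** By part (1), the trivial representation annihilates every proper closed ideal. So G is Wiener.

The powers of s₀ are linearly independent, as one sees by applying them to the sequence 111…. Hence R contains a polynomial ring 𝔽₂[T]. So G contains EL₂(𝔽₂[T]) = SL₂(𝔽₂[T]), which contains a non-abelian free group. Thus G is not amenable.

If B is finitely generated, so is the ring R. For a finitely generated unital ring R and n ≥ 3, the group EL_n(R) is finitely generated and has property (T) [EJ].

**Part (3).** Let H be countable. Every countable group embeds in a finitely generated simple group [Ha]. Embed H×ℤ in such a group Λ, which is then infinite and perfect. Let D be the algebraic tensor product ⨂_Λ M₂(𝔽₂). Let B = D⋊Λ be the skew group algebra of the shift action. Then B is finitely generated. The algebra D is simple with centre 𝔽₂, because it is a directed union of matrix algebras.

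Let k ∈ Λ∖{1} and 0 ≠ d ∈ D. Choose j ∈ Λ such that d involves neither the tensor factor j nor the factor kj. For non-scalar x in the factor j we have xd ≠ d·k(x). Comparing coefficients shows that the centralizer of D in B is 𝔽₂. In particular, B has centre 𝔽₂.

In a non-zero ideal of B, take a non-zero element ∑d_k k with the fewest terms. Translating, and using that D is simple, we may assume that its identity coefficient is 1. Its commutators with D then have fewer terms, so they vanish. The element is therefore 1, and B is simple.

Finally, Λ ≤ R^×. By Whitehead's lemma, diag([a,b],1,1,1) ∈ EL₄(R) for all units a, b of R. Since Λ is perfect, k ↦ diag(k,1,1,1) embeds Λ in G_B. ∎

## 3. Proof of Theorem B

Regard G as a group of unitaries in C\*ᵣ(G), and let tr be the canonical faithful trace. For H ≤ G we have C\*ᵣ(H) ⊂ C\*ᵣ(G). Say that a closed ideal I *meets* H if I ∩ C\*ᵣ(H) ≠ 0. We use three standard facts.

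- **(F1)** If I does not meet H, then every state of C\*ᵣ(H) extends to a state of C\*ᵣ(G) that vanishes on I. This holds because C\*ᵣ(H) embeds in the quotient by I.
- **(F2)** Suppose that for each finite P ⊂ G∖{1} some state vanishes on both I and P. Then I = 0, because these states converge weak\* to tr.
- **(F3)** If I meets a directed union of subgroups, then it meets one of them. Otherwise the quotient map would be isometric on a dense subalgebra of the C\*-algebra of the union.

### 3.1. The smooth cut-off

The following lemma is known [BLSV]. We prove it with Dixmier's growth estimate [Di] and the cut-off used in [CFM].

**Lemma 3.** *If H is finitely generated and virtually abelian, then every non-zero closed ideal J of C\*ᵣ(H) contains a non-zero element of ℓ¹(H).*

*Proof.* Take a positive x ∈ J of norm 1, and a self-adjoint y ∈ ℂ[H] with ‖x−y‖ < 1/3. Let F ∈ C_c^∞(ℝ) vanish on [−1/3,1/3] and equal 1 on [2/3,4/3]. The spectrum of y meets the second interval, so F(y) ≠ 0. The image of y modulo J has norm below 1/3, so F(y) ∈ J.

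Let S = supp(y) ∪ {1} and n = ⌈6|t|‖y‖₁⌉. In the series for e^{ity}, the terms of degree greater than n have total ℓ¹-norm at most 1. The other terms are supported in Sⁿ. Since e^{ity} has ℓ²-norm 1, the Cauchy–Schwarz inequality gives ‖e^{ity}‖₁ ≤ 1+|Sⁿ|^{1/2}. This bound is polynomial in |t|. So the Fourier inversion integral for F(y) converges in ℓ¹(H). ∎

It remains to show that every non-zero closed ideal meets such a subgroup H.

### 3.2. Elementary amenable groups

**Lemma 4.** *Let N be an amenable normal subgroup of Γ, and let I be a non-zero closed ideal of C\*ᵣ(Γ). There is a finitely generated D ≤ Γ such that the centralizer C = C_N(D) has finite index in N and I meets CD.*

*Proof.* Suppose not, and fix a finite set P ⊂ Γ∖{1}. Let D be generated by those g ∈ P for which C_N(g) has finite index in N. Then C = C_N(D) has finite index in N, so I does not meet CD.

By (F1), the states that vanish on I and on CD∖{1} form a non-empty set. This set is weak\* compact, convex, and invariant under conjugation by C. Since C is amenable, the set contains a C-invariant state φ.

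Let g ∈ P∖D. The group C′ = C ∩ g⁻¹Cg has finite index in N, while C_N(g) has infinite index. So g has infinitely many distinct C′-conjugates g₁, g₂, …. They all lie in Cg, because cgc⁻¹ = c(gc⁻¹g⁻¹)g. Hence φ(g_ig_j⁻¹) = 0 for i ≠ j. For a = (g₁+⋯+g_n)/n we obtain

$$|\varphi(g)|^2=|\varphi(a)|^2\le\varphi(aa^*)=1/n .$$

So φ(g) = 0. Thus φ vanishes on all of P, and (F2) gives I = 0, a contradiction. ∎

The induction works once we carry along an arbitrary commuting subgroup. Consider the following property of a group E.

> **(∗)** Whenever Γ = EK, where K is a subgroup that centralizes E, every non-zero closed ideal of C\*ᵣ(Γ) meets HK for some finitely generated virtually abelian H ≤ E.

**Proposition 5.** *Every elementary amenable group satisfies* (∗).

*Proof.* Let 𝒞 be the class of amenable groups all of whose subgroups satisfy (∗). It contains the trivial group. By (F3), it is closed under directed unions.

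By [KLM, §3], every elementary amenable group is obtained from the trivial group by transfinitely iterating two operations: directed unions, and extensions with finitely generated virtually abelian quotient. Such a quotient has a finite subnormal series with finite or cyclic factors. So it suffices to show that E ∈ 𝒞 whenever E has a normal subgroup N ∈ 𝒞 with E/N finite or cyclic. Subgroups of E have the same form, so we need only prove (∗) for E itself.

Let Γ = EK and I ≠ 0 be as in (∗). Then N is normal in Γ. Lemma 4 gives a subgroup D₀ with finitely many generators e_ik_i, where e_i ∈ E and k_i ∈ K. Let D be generated by the e_i. Then C = C_N(D₀) = C_N(D) has finite index in N, and I meets CD₀ ⊂ C(DK).

The subgroup DK centralizes C, and C satisfies (∗) because C ≤ N. Apply (∗) to the ideal I ∩ C\*ᵣ(CDK). It shows that I meets HDK for some finitely generated virtually abelian H ≤ C.

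The group D∩C is central in D and has finite index in D∩N. The quotient D/(D∩N) is finite or cyclic. Hence D/(D∩C) is virtually cyclic. A group that is cyclic modulo a central subgroup is abelian, so D is virtually abelian. Therefore HD, which is a quotient of H×D, is a finitely generated virtually abelian subgroup of E. This proves (∗) for E. ∎

### 3.3. Reduction to amenable subgroups

**Proposition 6.** *For any group G, every non-zero closed ideal I of C\*ᵣ(G) meets an amenable subgroup.*

*Proof.* We adapt the boundary method of [KK, BKKO]. Those papers give the following facts about the Furstenberg boundary X of G.

- Every stabilizer G_x is amenable, and every set Fix(g) ⊂ X is clopen.
- *Injectivity:* equivariant unital completely positive (ucp) maps into C(X) extend along unital inclusions of G-C\*-algebras.
- *Rigidity:* the identity is the only equivariant ucp map C(X) → C(X).

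Suppose that I meets no G_x. Let Z be the set of pairs (x,φ), where x ∈ X and φ is a state that vanishes on I and on G_x∖{1}. The set Z is G-invariant, where G acts on states by conjugation. It is compact because each Fix(g) is open. By (F1) it projects onto X, so C(X) ⊂ C(Z).

Injectivity gives an equivariant ucp map Θ: C(Z) → C(X) that is the identity on C(X). Such a map is C(X)-linear. For a ∈ C\*ᵣ(G), put â(x,φ) = φ(a) and Φ(a) = Θ(â). Then Φ is equivariant and ucp, and it vanishes on I.

Let g ≠ 1. The function ĝ vanishes over the clopen set Fix(g). So Φ(g) vanishes on Fix(g).

Now extend Φ to an equivariant ucp map C(X)⋊ᵣG → C(X). By rigidity the extension is the identity on C(X), so it is a C(X)-bimodule map. Thus Φ(g)f = (g·f)Φ(g) for all f ∈ C(X). This forces Φ(g) to vanish off Fix(g) as well.

Hence Φ = tr(·)1. Since Φ vanishes on I, we get I = 0, a contradiction. ∎

### 3.4. Micro-supported groups

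**Proposition 7.** *If G is micro-supported, then every non-zero closed ideal I of C\*ᵣ(G) meets a finitely generated abelian subgroup.*

*Proof.* Suppose not, and fix a finite set P ⊂ G∖{1}. The space has no isolated points, since no non-trivial element is supported on a single point. So each g ∈ P moves infinitely many points. We can therefore choose non-empty open sets U_g such that the 2|P| sets U_g and gU_g are pairwise disjoint.

Choose a_g ≠ 1 supported in U_g, and put a′_g = ga_gg⁻¹. The group A generated by these elements is the direct product of the 2|P| cyclic groups they generate. Take a character χ of A with χ(a_g) = 1 and χ(a′_g) ≠ 1 for all g ∈ P.

By (F1), χ extends to a state φ that vanishes on I. The group A lies in the multiplicative domain of φ. Hence

$$\varphi(g)=\varphi(ga_g)=\varphi(a'_gg)=\chi(a'_g)\varphi(g)\qquad(g\in P).$$

So φ vanishes on P, and (F2) gives I = 0, a contradiction. ∎

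### 3.5. End of the proof

Let I be a non-zero closed ideal. Under the first hypothesis of Theorem B, Proposition 6 shows that I meets an elementary amenable subgroup E. Proposition 5, with K trivial, shows that I meets a finitely generated virtually abelian subgroup of E. Under the second hypothesis, use Proposition 7 instead. In both cases Lemma 3 gives the main assertion.

If G is amenable, every C\*-norm on ℓ¹(G) comes from a quotient of C\*(G) = C\*ᵣ(G). The kernel of that quotient has zero intersection with ℓ¹(G), so it is zero. This proves C\*-uniqueness.

By the Tits alternative, an amenable linear group is locally virtually solvable, hence elementary amenable. This gives the statement on linear groups. ∎

## 4. Proof of Theorem C

Let Γ be a finitely generated group without Yu's property A [Os]. Its uniform Roe algebra 𝒰 is the C\*-algebra on ℓ²(Γ) generated by ℓ^∞(Γ) and the left translations λ_γ. An element of 𝒰 is a *ghost* if its matrix entries tend to zero at infinity in Γ×Γ. The ghosts form a closed ideal 𝒢 that contains the compact operators 𝒦. Since Γ lacks property A, the theorem of Roe and Willett [RW] gives 𝒢 ≠ 𝒦.

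Let A be the group of all functions Γ → {±1}, and let G = A⋊Γ. Let π be the representation of G on ℓ²(Γ) by multiplications and translations. It is induced from a character of the amenable group A, so it extends to C\*ᵣ(G). Its image is 𝒰, because A spans a dense subspace of ℓ^∞(Γ). Thus π⁻¹(𝒢) ≠ π⁻¹(𝒦).

For f ∈ ℓ¹(G) we have π(f) = ∑_γ m_γλ_γ, with m_γ ∈ ℓ^∞(Γ) and ∑‖m_γ‖_∞ ≤ ‖f‖₁. The values of m_γ are matrix entries of π(f). So if π(f) is a ghost, then each m_γ lies in c₀(Γ), and π(f) is compact. Hence π⁻¹(𝒢) and π⁻¹(𝒦) have the same intersection with ℓ¹(G).

By [AT, §3], if ℓ¹ separates the closed ideals for every finitely generated subgroup of a group, then it does so for the whole group. So some finitely generated subgroup of G has the stated property. ∎

## References

- [AR] A. Austad, S. Raum, *Detecting ideals in reduced crossed product C\*-algebras of topological dynamical systems*, arXiv:2301.01027.
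- [AT] A. Austad, H. Thiel, *The ideal separation property for reduced group C\*-algebras*, arXiv:2408.14880.
- [BHPS] K. Bonvallet, B. Hartley, D. Passman, M. Smith, *Group rings with simple augmentation ideals*, Proc. Amer. Math. Soc. 56 (1976).
- [BKKO] E. Breuillard, M. Kalantar, M. Kennedy, N. Ozawa, *C\*-simplicity and the unique trace property for discrete groups*, Publ. Math. IHÉS 126 (2017).
- [BLSV] J. Boidol, H. Leptin, J. Schürman, D. Vahle, *Räume primitiver Ideale von Gruppenalgebren*, Math. Ann. 236 (1978).
- [CFM] R. Cabral, M. Forger, S. Melo, *Differential norms and Rieffel algebras*, arXiv, October 2021.
- [Cu] J. Cuntz, *Simple C\*-algebras generated by isometries*, Comm. Math. Phys. 57 (1977).
- [CW] M. Carter, J. T. White, *Non-Wiener groups with a Gelfand pair*, arXiv:2602.20364.
- [Di] J. Dixmier, *Opérateurs de rang fini dans les représentations unitaires*, Publ. Math. IHÉS 6 (1960).
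- [EJ] M. Ershov, A. Jaikin-Zapirain, *Property (T) for noncommutative universal lattices*, Invent. Math. 179 (2010).
- [Ha] P. Hall, *On the embedding of a group in a join of given groups*, J. Austral. Math. Soc. 17 (1974).
- [KK] M. Kalantar, M. Kennedy, *Boundaries of reduced C\*-algebras of discrete groups*, J. Reine Angew. Math. 727 (2017).
- [KLM] P. Kropholler, P. Linnell, J. Moody, *Applications of a new K-theoretic theorem to soluble group rings*, Proc. Amer. Math. Soc. 104 (1988).
- [Le] H. Leptin, *Ideal theory in group algebras of locally compact groups*, Invent. Math. 31 (1976).
- [LN] C.-W. Leung, C.-K. Ng, *Some permanence properties of C\*-unique groups*, J. Funct. Anal. 210 (2004).
- [Lo] V. Losert, *On the structure of groups with polynomial growth II*, J. London Math. Soc. 63 (2001).
- [Lu] J. Ludwig, *A class of symmetric and a class of Wiener group algebras*, J. Funct. Anal. 31 (1979).
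- [Om] T. Omland, *Discrete hermitian groups are FC-hypercentral*, arXiv:2610.40226.
- [Os] D. Osajda, *Small cancellation labellings of some infinite graphs and applications*, Acta Math. 225 (2020).
- [RW] J. Roe, R. Willett, *Ghostbusting and property A*, J. Funct. Anal. 266 (2014).
- [SW] E. Samei, M. Wiersma, *Quasi-Hermitian locally compact groups are amenable*, Adv. Math. 359 (2020).
- [U1] *Matrix generators for the unit groups of L_K(1,d)*, arXiv:2607.10351.
- [U2] *General linear and Steinberg groups over the Leavitt algebra L_{𝔽₂}(1,2)*, arXiv:2609.08428.
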